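\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\logg}{\underline{log}}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Herm}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\Nn}{\mathsf{N}}
\newcommand{\Mm}{\mathsf{M}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

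\title{Bernstein-type and Bennett-type inequalities for matrix martingales\\
with a doubly logarithmic dimension factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Bernstein-type and Bennett-type inequalities for unbounded $d\times d$
matrix martingales in which the usual factor $\log d$ is replaced by
$\log\log d+\log\kappa$. The parameter $\kappa$ compares $d$ times the weak
variance with the quadratic variation, and it is bounded for isotropic models.
The replacement takes place both in the variance term and in the term carrying
the size of the increments. The dependence on $d$ is optimal. As a consequence,
$O(\log\log d)$ random elements of any compact group have a spectral gap in any
given nontrivial $d$-dimensional irreducible representation, and for each fixed
$\delta>0$ a sum of $n\ge(\log d)^{\delta}$ of them has norm $O(\sqrt n)$. We also
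show that the Alon--Roichman theorem holds with the number of conjugacy classes
in place of the order of the group, and we obtain a bound for sample covariance
matrices of adapted vectors with four moments.
\end{abstract}

\section{Introduction}

Concentration inequalities for sums of random matrices are standard tools in
statistics, graph theory, numerical analysis and quantum information. They have
the same form as their scalar versions, except that the confidence parameter $x$
becomes $x+\ln d$. When the summands commute, this is a union bound over $d$
eigenvalues and cannot be avoided. When they are far from commuting it is
wasteful, and much recent work has gone into removing the logarithm from the
variance term. It has stayed in the term that carries the size of the summands.
These inequalities therefore say nothing about a sum of fewer than $\ln d$
matrices of norm one.

This paper shows that for isotropic models the true threshold is $\ln\ln d$. We
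work with martingales and assume only that the increments are square integrable.

\subsection{Related works}

Below, $S_k=X_1+\dots+X_k$ is a martingale and $h(t)=(1+t)\ln(1+t)-t$.

\paragraph{Scalar case.}
Bennett's inequality was extended to martingales by Freedman \cite{Freedman}. We
will use it in the following form.

\begin{proposition}[Freedman's inequality]\label{prop:freedman}
Let $\xi_1,\dots,\xi_n$ be real and adapted, with $\E[\xi_k\mid\F_{k-1}]\le0$,
$\xi_k\le K$ and $\sum_k\E[\xi_k^2\mid\F_{k-1}]\le v$ almost surely. Then for $t>0$
\[
\P\Big(\max_{k\le n}\sum_{i\le k}\xi_i\ge t\Big)
\le\exp\Big\{-\frac{v}{K^2}\,h\Big(\frac{Kt}{v}\Big)\Big\}.
\]
\end{proposition}

\paragraph{Matrix case.}
The matrix version is due to Oliveira \cite{Oliveira} and Tropp \cite{Tropp11}.

\begin{proposition}[\cite{Tropp11}, Theorem 3.1]\label{prop:tropp}
Let $X_1,\dots,X_n$ be Hermitian $d\times d$ martingale differences with
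$\lmax(X_k)\le K$. Then
\[
\P\Big(\max_{k\le n}\lmax(S_k)\ge t,\ \Big\|\sum_{k}\E[X_k^2\mid\F_{k-1}]\Big\|\le\sg^2\Big)
\le d\exp\Big\{-\frac{\sg^2}{K^2}\,h\Big(\frac{Kt}{\sg^2}\Big)\Big\}.
\]
\end{proposition}

This gives deviations of order $\sg\sqrt{\ln d}+K\ln d$. Minsker \cite{Minsker}
replaced $d$ by an effective rank. Kroshnin and Suvorikova \cite{KS}, whose paper
is our starting point, treated increments with finite conditional Orlicz norms and
derived an empirical Bernstein inequality. Bounds involving the quadratic
variation $\sum_kX_k^2$ are collected in \cite{HRMS}. In isotropic models the
effective rank is of order $d$, so all of these retain the factor $\ln d$.

\paragraph{Bounds with a dimension-free leading term.}
Bandeira, Boedihardjo and van Handel \cite{BBvH} showed that many Gaussian
matrices have norm of order $\sg$; see \cite{Fock} for a recent refinement.
Brailovskaya and van Handel \cite{BvH} transferred this to independent sums. Their
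upper bound was improved by Tropp, who also gave a martingale version.

\begin{proposition}[\cite{Tropp26}, Theorem 1.1]\label{prop:comparison}
Let $X_1,\dots,X_n$ be independent centered Hermitian $d\times d$ matrices with two
finite moments and $\lmax(X_k)\le K$. Let $Z$ be the centered Gaussian matrix with
the covariance of $S_n$, and put $\varphi=\E\lmax(Z)$ and
$v=\sup_{|u|=1}\operatorname{Var}\ip{u}{Zu}$. Then
\[
\E\lmax(S_n)\le\varphi+\sqrt{2\big(\tfrac13K\varphi+v\big)\ln d}+\tfrac13K\ln d .
\]
\end{proposition}

\paragraph{Random Cayley graphs.}
Alon and Roichman \cite{AR} proved that $O(\log|G|)$ random elements of a finite
group $G$ generate an expander. Proofs by matrix concentration \cite{LR,LS} replace
$|G|$ by the sum of the dimensions of the irreducible representations. That sum is
at least $|G|^{1/2}$, so only the constant changes. For a single representation of
dimension $d$, the same method needs $O(\log d)$ elements.

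\subsection{Contribution of the current study}

Let $\Herm(d)$ be the space of Hermitian $d\times d$ matrices. Throughout,
$X_1,\dots,X_n\in\Herm(d)$ are adapted to a filtration $(\F_k)$, with
$\E\norm{X_k}^2<\infty$ and $\E[X_k\mid\F_{k-1}]=0$. We write
\[
S_k=\sum_{i\le k}X_i,\qquad Q_k=\sum_{i\le k}X_i^2,\qquad
w_k=\sup_{|u|=|v|=1}\E\big[\,|\ip{u}{X_kv}|^2\bigm|\F_{k-1}\big].
\]
The \emph{conditional weak variance} $w_k$ is a continuous function of the
conditional covariances of the entries of $X_k$. In particular, it is
$\F_{k-1}$-measurable. One always has $\E[X_k^2\mid\F_{k-1}]\preccurlyeq d\,w_kI$.
Informally, we call a model isotropic when this estimate has the right order.

\paragraph{Doubly logarithmic bounds.}
Suppose that $\norm{Q_n}$ and $d\sum_kw_k$ are at most $\sg^2$ and that the
increments have norm at most $K$. Theorem~\ref{thm:main} gives, with high
probability,
\[
\max_{k\le n}\norm{S_k}\lesssim\sg\sqrt{\ln\ln d}+K\ln\ln d .
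\]
Its Bennett-type form improves the right-hand side to $O(\sg)$ once $\sg/K$
exceeds a fixed positive power of $\ln d$. The three assumptions need only hold on
an event, so the increments may have arbitrary tails.

\paragraph{Sharpness.}
Theorem~\ref{thm:sharp} shows that sums of $n$ random affine maps of a prime field
attain the Bennett-type bound up to a universal constant, for every $n$.

\paragraph{Corollaries.}
We obtain expanders of degree $O(\log\log d)$ from any irreducible representation,
any pairwise independent family of permutations and any unitary $2$-design. A
finite group with $k(G)$ conjugacy classes has random expanding sets of size
$O(\log k(G))$, and $O(r^{1/4})$ random elements suffice for the alternating group
$A_r$. To the best of our knowledge these statements are new.

\paragraph{Method.}
Suppose a fraction $\eps$ of the eigenvalues lies above some level. After the
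quadratic variation is subtracted, an increment can push eigenvalues higher only
through its compression to that spectral subspace. The normalized mean square of
this compression is of order $\eps^2$. So the fraction of eigenvalues is roughly
squared from one level to the next. This is a matrix counterpart of the layered
induction of Azar, Broder, Karlin and Upfal for balanced allocations \cite{ABKU}.
The induction starts from the regret bound for matrix multiplicative weights
\cite{TRW}. The use of resolvents to absorb off-diagonal terms is in the spirit of
the barrier method \cite{BSS}.

\subsection*{Organization of the paper}

Section~\ref{sec:main} states the inequalities, discusses their sharpness and
compares them with earlier bounds. Section~\ref{sec:cor} contains the applications.
All proofs are in Section~\ref{sec:proofs}.

\subsection*{Accepted notations}

\textbf{\textit{Matrices.}} The operator norm is $\norm{\cdot}$, the semidefinite
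order is $\preccurlyeq$, and $\tau=d^{-1}\tr$. Scalar functions act on Hermitian
matrices by the spectral calculus. Thus $H_+$ is the positive part of $H$, and
$\ind_J(H)$ is its spectral projection for an interval $J$. A scalar $a$ added to a
matrix stands for $aI$.

\noindent\textbf{\textit{Functions and constants.}} We put $\logg t=\max(\ln t,1)$ and
\[
\ell=\logg\logg d .
\]
The letters $C$ and $c$ denote positive universal constants, which may change from
line to line.

\section{Main results}\label{sec:main}

For $\sg_*,K,x>0$, let
\begin{equation}\label{eq:beta}
\beta=\frac{\sg_*^2}{K}\,h^{-1}\Big(\frac{K^2x}{\sg_*^2}\Big)
\le\sg_*\sqrt{2x}+\frac{Kx}{3}
\end{equation}
be the deviation level in the scalar Bennett inequality with variance $\sg_*^2$.

\subsection{Bernstein- and Bennett-type bounds}

\begin{theorem}\label{thm:main}
Fix $\sg,\sg_*,K,x>0$. Put $\kappa=1+d\sg_*^2/\sg^2$ and define the event
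\[
E=\Big\{\norm{Q_n}\le\sg^2,\quad\sum_{k\le n}w_k\le\sg_*^2,\quad
\max_{k\le n}\norm{X_k}\le K\Big\}.
\]
Each of the following bounds holds on $E$, outside a set of probability at most
$2e^{-x}$:
\begin{align}
\max_{k\le n}\lmax(S_k)&\le\beta+4\sg\sqrt{\Lambda}+64K\Lambda,
&\Lambda&=6\ell+2\ln\kappa+7\sqrt x+21,\tag{Ber}\label{ber}\\
\max_{k\le n}\lmax(S_k)&\le\beta+C\big(\sg\sqrt L+KL\big),
&L&=1+\frac{\ell}{\logg\big(\sg^2/(K^2\ell)\big)}+\ln\kappa+\sqrt x .\tag{Ben}\label{ben}
\end{align}
\end{theorem}

Applying the theorem to $-X_k$ bounds the norm. For bounded $\kappa$ and $x$, the
right-hand side of \eqref{ben} passes through three regimes.

\textbf{\textit{Few summands.}} If $\sg\le K\sqrt\ell$, it is $O(K\ell)$.

\textbf{\textit{Intermediate range.}} If $\sg\ge K\sqrt\ell$ and $\sg\le K\logg d$,
it has order $\sg\sqrt{\ell/\logg(\sg^2/(K^2\ell))}$.

\textbf{\textit{Many summands.}} If $\sg\ge K(\logg d)^{\delta}$ for a fixed
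$\delta>0$, it is $O_\delta(\sg)$.

\medskip
Both bounds come from a self-normalized inequality, in which $Q_k$ is not assumed
to be bounded.

\begin{theorem}[Self-normalized form]\label{thm:self}
Fix $\sg_*,K,x>0$, an integer $m\ge4$, and $0<\theta\le1/(m^3K)$. Let
$E_0=\{\sum_kw_k\le\sg_*^2,\ \max_k\norm{X_k}\le K\}$. On $E_0$, outside a set of
probability at most $2e^{-x}$,
\[
\max_{k\le n}\lmax\big(\theta S_k-2\theta^2Q_k\big)
\le\theta\beta+\frac{8\ell}{\ln m}+2\ln\big(1+d\theta^2\sg_*^2\big)+7\sqrt x+21 .
\]
\end{theorem}

\subsection{Sharpness}

Let $p\ge3$ be prime. The maps $z\mapsto az+b$ with $a\ne0$ form a group acting
$2$-transitively on $\mathbb F_p$. Its representation $\pi$ on functions with zero
sum is therefore irreducible, of dimension $d=p-1$.

\begin{theorem}\label{thm:sharp}
Let $g_1,\dots,g_n$ be independent uniformly random affine maps of $\mathbb F_p$.
For all $n$ and $p$,
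\[
\Big(\E\Big\|\sum_{k\le n}\pi(g_k)\Big\|^2\Big)^{1/2}
\ge c\min\Big\{n,\ \sqrt{n\Big(1+\frac{\ell}{\logg(n/\ell)}\Big)}\Big\}.
\]
If $p$ is large and $n\le\ell/20$, then $\norm{\sum_k\pi(g_k)}\ge n/12$ for every
choice of the maps.
\end{theorem}

This matches the upper bound that \eqref{ben} gives in Corollary~\ref{cor:iso}
below. That few affine maps cannot expand goes back to Klawe \cite{Klawe}; see also
\cite{LW}. Our proof is a quantitative form of the underlying F\o lner set argument.

\begin{remark}[The term $\sqrt x$]\label{rem:pauli}
Let $X_k$ be independent uniformly random signed Pauli matrices. Then $Q_n=nI$ and
$w_k=1/d$. Given the past, $X_k$ commutes with all earlier matrices with probability
at least $2^{-(k-1)}$. In that case it preserves their common fixed subspace. If
this subspace is nonzero, then at least one of $\pm X_k$ fixes a nonzero vector in
it. Hence $\P(\lmax(S_n)=n)\ge2^{-n(n+1)/2}$ for every $d$. Letting $d\to\infty$
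along $\ln d=n^2$ shows that $\sqrt x$ cannot be replaced by a smaller power of $x$.
\end{remark}

\begin{remark}[The quadratic variation]
One cannot replace $Q_n$ by the predictable variance. Take $n=d$ independent
increments $\pm(e_ie_j^*+e_je_i^*)$, with a random sign and a uniformly random pair
$i\ne j$. Then $K=1$, $\sum_k\E X_k^2=2I$ and $d\sum_kw_k=O(1)$. The largest degree
of the resulting random graph has order $\ln d/\ln\ln d$, so $\norm{S_n}$ is
typically at least of order $\sqrt{\ln d/\ln\ln d}$.
\end{remark}

\subsection{Comparison with other results}

\paragraph{Freedman-type bounds, Proposition~\ref{prop:tropp} and \cite{KS}.}
In these results $\ln d+x$ plays the role of $\Lambda$. If $\sg_*\le\sg$, then
$\kappa\le1+d$, so \eqref{ber} is never worse in its dependence on $d$. Diagonal
matrices show that $\ln\kappa$ is needed when $\kappa$ has order $d$. For bounded
$\kappa$ the gain is exponential. On the other hand, the bounds of \cite{Tropp11,KS}
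use the predictable variance, cover one-sided assumptions, and have better numerical
constants.

\paragraph{Gaussian comparison, Proposition~\ref{prop:comparison} and \cite{BvH}.}
Consider $n$ isotropic summands of norm one. Proposition~\ref{prop:comparison} beats
the trivial bound $n$ only for $n\gtrsim\ln d$, and it gives the order $\sqrt n$ only
for $n\gtrsim(\ln d)^2$. The corresponding thresholds in Theorem~\ref{thm:main} are
$\ln\ln d$ and $(\ln d)^\delta$. The conditional covariances in our theorem may also
depend arbitrarily on the past. We do not recover the sharp leading constant that
comparison theorems provide when $n$ is large, nor do we remove the logarithm for
non-isotropic models as they can.

\section{Corollaries}\label{sec:cor}

\subsection{Isotropic contractions}

\begin{corollary}\label{cor:iso}
Let $U_1,\dots,U_n$ be complex $d\times d$ martingale differences such that
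$\norm{U_k}\le1$ and $\E[|\ip{u}{U_kv}|^2\mid\F_{k-1}]\le1/d$ for all unit vectors
$u,v$. Then
\begin{equation}\label{eq:iso1}
\Big(\E\Big\|\sum_{k\le n}U_k\Big\|^2\Big)^{1/2}
\le C\sqrt{n\Big(1+\frac{\ell}{\logg(n/\ell)}\Big)} .
\end{equation}
Moreover, if $0<\eta<1$ and $n\ge C\eta^{-2}\ell$, then
\begin{equation}\label{eq:iso2}
\P\Big(\Big\|\sum_{k\le n}U_k\Big\|>\eta n\Big)
\le2\exp\big\{-c\,\eta^4\,n\min(n,\logg d)\big\}.
\end{equation}
\end{corollary}

By Schur orthogonality, the hypotheses hold for $U_k=\pi(g_k)$ when the $g_k$ are
independent Haar elements of a compact group and $\pi$ is a nontrivial irreducible
unitary representation. Since only two moments are involved, they also hold in the
following cases.

\textbf{\textit{Pairwise independent permutations.}} Let $U_k$ be independent random
permutations of $d+1$ points, each mapping every pair of distinct points to a
uniformly random such pair, and let them act on vectors with zero sum. Then
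$O(\log\log d)$ of them form an expander with high probability.

\textbf{\textit{Unitary $2$-designs.}} Let $U_k$ be conjugation by an independent
element of a unitary $2$-design on $\mathbb C^D$, acting on traceless matrices. Then
$O(\log\log D)$ of them form a quantum expander with high probability.

\subsection{Random Cayley graphs}

Let $G$ be a nontrivial finite group with $k(G)$ conjugacy classes. Let $z(G)$ be the
least $z\ge0$ such that $\sum_{\pi\ne1}\max(d_\pi,e)^{-z}\le1$. Here $\pi$ runs over
the nontrivial irreducible representations and $d_\pi$ is the dimension. Clearly
$z(G)\le\ln k(G)$.

\begin{corollary}\label{cor:cayley}
Let $0<\eta,\delta<1$, and let $g_1,\dots,g_n$ be independent uniform elements of
$G$, where
\[
n\ge C\eta^{-4}\Big(\logg\logg|G|+\sqrt{\ln k(G)}+z(G)+\ln\frac1\delta\Big).
\]
With probability at least $1-\delta$, all nontrivial eigenvalues of the simple random
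walk on the Cayley graph with generators $g_1^{\pm1},\dots,g_n^{\pm1}$ lie in
$[-\eta,\eta]$.
\end{corollary}

Pyber \cite{Pyber} proved that $k(G)\ge c\ln|G|/(\ln\ln|G|)^8$ for $|G|\ge3$. Hence,
for fixed $\eta$ and $\delta$, \emph{$O(\log k(G))$ random elements suffice in every
finite group}. For abelian groups this is the Alon--Roichman bound.

For the alternating groups, Liebeck and Shalev \cite{LiSh} showed that
$\sum_{\pi\ne1}d_\pi^{-s}=O(r^{-s})$ for $G=A_r$ and each fixed $s>0$. So
$z(A_r)=O(1)$. Also $\ln k(A_r)=O(\sqrt r)$, by the bound on the number of
partitions. Thus $O(r^{1/4})$ random elements suffice, where the Alon--Roichman
theorem requires order $r\log r$.

\subsection{Covariance matrices}

\begin{corollary}\label{cor:cov}
Let $y_1,\dots,y_n\in\mathbb R^d$ be adapted, with $\E[y_ky_k^\top\mid\F_{k-1}]=I$ and
$\E[\ip{u}{y_k}^4\mid\F_{k-1}]\le B$ for all unit $u\in\mathbb R^d$. There is $C_B$,
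depending only on $B$, such that for $K\ge d$ and $n\ge C_BK\ell$,
\[
\Big\|\frac1n\sum_{k\le n}y_ky_k^\top-I\Big\|
\le C_B\sqrt{\frac Kn\Big(1+\frac{\ell}{\logg(n/(K\ell))}\Big)}
\]
with probability at least $0.99-\P(\max_k|y_k|^2>K)$.
\end{corollary}

Proposition~\ref{prop:tropp} gives $\sqrt{K\ln d/n}$ here. For independent vectors
with more than four moments, Vershynin \cite{Vershynin} obtained a bound with a power
of $\ln\ln d$, and Tikhomirov \cite{Tikhomirov} obtained the optimal rate.
Corollary~\ref{cor:cov} uses exactly four moments and does not need independence.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:self}}

Replacing $X_k$ by $\theta X_k$, we may assume that $\theta=1$ and $K\le m^{-3}$.
Multiplying $X_k$ by the predictable indicator of $\{w_1+\dots+w_k\le\sg_*^2\}$ changes
nothing on $E_0$. So we also assume that $\sum_kw_k\le\sg_*^2$ always. Put
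\[
s=d\sg_*^2,\qquad H_0=0,\qquad H_k=H_{k-1}+X_k-2X_k^2-\frac{w_k}{\sg_*^2}.
\]
Then $S_k-2Q_k\preccurlyeq H_k+1$. Since $t-2t^2\le1$, we also have
$H_k\preccurlyeq H_{k-1}+1$.

If $A,B\succcurlyeq0$ are bounded and $\F_{k-1}$-measurable, expanding $B$ in its
eigenbasis gives
\begin{equation}\label{eq:weak}
\E[X_kBX_k\mid\F_{k-1}]\preccurlyeq w_k\tr B,\qquad
\E[\tau(AX_kBX_k)\mid\F_{k-1}]\le d\,w_k\,\tau(A)\,\tau(B).
\end{equation}

We begin with the deterministic inequality on which the proof rests.

\begin{lemma}\label{lem:compress}
Let $H,X\in\Herm(d)$, $0<\Delta\le1$ and $\norm X\le\Delta/2$. Put
$P=\ind_{(-\Delta,\infty)}(H)$, and let $G=g(H)$ with $g(t)=2/|t|$ on $(-1,-\Delta]$
and $g=0$ elsewhere. Then
\[
H+X-2X^2\preccurlyeq H_++PXP+PXGXP .
\]
\end{lemma}

\begin{proof}
Let $P_1=\ind_{(-1,-\Delta]}(H)$ and $P_2=\ind_{(-\infty,-1]}(H)$, so that
$P+P_1+P_2=I$. We have
\[
X=(P+P_1)X(P+P_1)+P_2X+XP_2-P_2XP_2 .
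\]
From $(2X-P_2)^2\succcurlyeq0$ we get $P_2X+XP_2\preccurlyeq2X^2+\frac12P_2$. Also
$-P_2XP_2\preccurlyeq\frac12P_2$. Therefore
\[
X-2X^2\preccurlyeq PXP+PXP_1+P_1XP+P_1XP_1+P_2 .
\]
Let $G'=\frac12P_1|H|$, so that $GG'=P_1$. Expanding $R^*R\succcurlyeq0$ for
$R=G^{1/2}XP-G'^{1/2}$ gives $PXP_1+P_1XP\preccurlyeq PXGXP+G'$. Moreover,
$P_1XP_1\preccurlyeq\frac\Delta2P_1\preccurlyeq G'$. It remains to note that
$H+2G'+P_2\preccurlyeq H_+$, which is clear on the range of each of the three
projections.
\end{proof}

The next lemma controls the bulk of the spectrum. Put $\rho_k=e^{H_k}/\tr e^{H_k}$ and
$\xi_k=\tr(\rho_{k-1}X_k)$. Call a time $k$ \emph{regular} if $\norm{X_i}\le K$ and
$\xi_1+\dots+\xi_i\le\beta$ for all $i\le k$. The regular times form an initial segment
of $\{0,\dots,n\}$.

\begin{lemma}\label{lem:bulk}
If $k$ is regular, then $\tau(e^{H_k})\le e^{\beta}$. On $E_0$, the time $n$ is regular
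outside a set of probability at most $e^{-x}$.
\end{lemma}

\begin{proof}
For $|t|\le1/2$ we have $e^{t-2t^2}\le1+t$. If $\norm{X_i}\le K$, the Golden--Thompson
inequality therefore gives
\[
\tr e^{H_i}\le\tr\big(e^{H_{i-1}}(1+X_i)\big)\le e^{\xi_i}\tr e^{H_{i-1}} .
\]
This proves the first claim. By convexity, $\E[\xi_k^2\mid\F_{k-1}]\le w_k$. The
variables $\min(\xi_k,K)$ satisfy the assumptions of Proposition~\ref{prop:freedman}
with $v=\sg_*^2$, and they equal $\xi_k$ on $E_0$. The second claim follows
from~\eqref{eq:beta}.
\end{proof}

\paragraph{The layers.}
Define $\eps$ by $\sqrt\eps=e^{-\sqrt x}/(67(1+s))$. Then $\eps\le8^{-4}$ and
$20s\eps\le1$. We introduce gaps and levels by
\[
\Delta_i=\max(2^{-i},1/m)\quad(i\ge1),\qquad
a_i=2(\Delta_1+\dots+\Delta_i),\quad c_i=a_i+\Delta_{i+1}\quad(i\ge0).
\]
Thus $a_0=0$, $a_1=1$, and $c_i$ is the midpoint of $[a_i,a_{i+1}]$. The permitted
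fractions of eigenvalues are
\[
\eps_i=\eps\quad(i\le0),\qquad \eps_i=\eps_{i-1}\sqrt{\eps_{i-m}}\quad(i\ge1).
\]
This sequence is nonincreasing, and for $i\ge0$
\begin{equation}\label{eq:geom}
\eps_i\le\eps^{1+i/2},\qquad \sqrt{\eps_i}\le8^{-i}\sqrt\eps .
\end{equation}
For $H\in\Herm(d)$ and $a\in\mathbb R$, put
\[
\Nn(H,a)=\tau\big(\ind_{(a,\infty)}(H)\big),\qquad \Mm(H,a)=\tau\big((H-a)_+^2\big).
\]
We call $H$ \emph{good} if
\[
\Nn(H,0)\le\eps\qquad\text{and}\qquad
\Mm(H,a_i)\le\eps_i\Delta_{i+1}^2\quad\text{for all }i\ge1 .
\]
By Weyl's monotonicity principle, if $H$ is good and $H'\preccurlyeq H$, then $H'$ is
good.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item[(i)] If $H$ is good, then $\Nn(H,c_i)\le\eps_i$ for all $i\ge0$, and
$\lmax(H)\le8\ell/\ln m+13/2$.
\item[(ii)] If $H+4$ is good, then $\Mm(H,a_i)\le\eps_i^{3/2}\Delta_{i+1}^2$ for all
$i\ge1$.
\end{enumerate}
\end{lemma}

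\begin{proof}
(i) For $i\ge1$ we have $\Nn(H,c_i)\le\Mm(H,a_i)/\Delta_{i+1}^2\le\eps_i$. For $i=0$ use
$\Nn(H,0)\le\eps$.

Let $q_i=\ln(1/\eps_i)$, so that $q_j-q_{j-1}=q_{j-m}/2$ for $j\ge1$. Summing over
$i+m<j\le i+2m$ gives $q_{i+2m}\ge\frac m2q_i\ge\sqrt m\,q_i$ for $i\ge0$. Take
$j=\lceil2\ell/\ln m\rceil$. Since $q_0>1$, we get $q_{2mj}>e^{\ell}\ge\ln d$, that is,
$\eps_{2mj}<1/d$. So $H$ has no eigenvalue above $c_{2mj}$. As
$\Delta_i\le2^{-i}+1/m$, we have $c_{2mj}\le4j+5/2$, and the claim follows.

(ii) The same bound on $\Delta_i$ gives $a_{i+m}\le a_i+4$. Hence
\[
\Mm(H,a_i)\le\Mm(H+4,a_{i+m})\le\eps_{i+m}\Delta_{i+1}^2 .
\]
Finally, $\eps_{i+m}=\eps_{i+m-1}\sqrt{\eps_i}\le\eps_i^{3/2}$.
\end{proof}

While the matrix is good, each layer grows very slowly.

\begin{lemma}\label{lem:drift}
Let $u\in\mathbb R$ and $i\ge1$, and put
$D_i=2s\,\eps_{i-1}\big(\eps_{i-1}+4m^{-4}\eps_{i-m}\big)$. On the event that
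$H_{k-1}-u$ is good,
\[
\E\Big[\Mm(H_k-u,a_i)\,\ind\{\norm{X_k}\le K\}\Bigm|\F_{k-1}\Big]
\le\Mm(H_{k-1}-u,a_i)+D_i\,\frac{w_k}{\sg_*^2}.
\]
Moreover,
\begin{equation}\label{eq:sumD}
\sum_{i\ge1}\frac{D_i}{\eps_i\Delta_{i+1}^2}\le67s\sqrt\eps .
\end{equation}
\end{lemma}

\begin{proof}
Write $H=H_{k-1}-u$, $X=X_k$, $w=w_k$, and let $\E'$ denote expectation given
$\F_{k-1}$. Let $P$ and $G$ be the matrices of Lemma~\ref{lem:compress} for $H-a_i$ and
$\Delta=\Delta_i$. Since $a_i-\Delta_i=c_{i-1}$, Lemma~\ref{lem:good} gives
$\tau(P)\le\eps_{i-1}$. Also $\norm G\le2m$, and $G$ is supported on the eigenvalues of
$H$ in $(a_i-1,c_{i-1}]$.

\emph{Two bounds on $\tau(G)$.} We claim that
\begin{equation}\label{eq:G}
\tau(G)\le2m\,\eps_{i-m}\qquad\text{and}\qquad\tau(G)\le20\eps .
\end{equation}
For the first it suffices to show that $\Nn(H,a_i-1)\le\eps_{i-m}$. If $i\le m$, this
holds because $a_i-1\ge0$. If $i>m$, it holds because
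$c_{i-m}\le a_{i-m+1}\le a_i-2(m-1)/m\le a_i-1$.

For the second, split $(0,c_{i-1}]$ into $(0,c_0]$ and the intervals $(c_{j-1},c_j]$
with $1\le j<i$. The first interval contains a fraction at most $\eps$ of the
eigenvalues, at distance at least $1/2$ from $a_i$. The $j$-th contains a fraction at
most $\eps_{j-1}$, at distance at least $\Delta_{j+1}\ge2^{-j-1}$. By \eqref{eq:geom},
\[
\tau(G)\le4\eps+\sum_{j\ge1}2^{j+2}\eps_{j-1}
\le4\eps+8\eps\sum_{j\ge0}(2\sqrt\eps)^j\le20\eps .
\]

\emph{The one-step estimate.} Put $A=(H-a_i)_+$ and
$B=PXGXP\,\ind\{\norm X\le K\}$. By \eqref{eq:weak}, \eqref{eq:G} and $20s\eps\le1$,
\[
\E'B\preccurlyeq w\tr G\le20\eps\,d\,w\le w/\sg_*^2 .
\]
Since $K\le m^{-3}\le\Delta_i/2$, Lemma~\ref{lem:compress} shows that on
$\{\norm X\le K\}$
\[
H_k-u-a_i\preccurlyeq A+W,\qquad\text{where } W=PXP+B-\E'B .
\]
By Weyl's principle,
\[
\Mm(H_k-u,a_i)\,\ind\{\norm X\le K\}\le\tau\big((A+W)^2\big).
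\]
This also holds when $\norm X>K$, because the right-hand side is nonnegative. That is
why no truncation of $X$ is needed.

Now $W$ is $PXP+B$ minus its conditional mean. Therefore
\[
\E'\tau\big((A+W)^2\big)\le\tau(A^2)+2\E'\tau(PXPX)+2\E'\tau(B^2).
\]
By \eqref{eq:weak}, $\E'\tau(PXPX)\le d\,w\,\eps_{i-1}^2$. Also $\norm B\le2mK^2$, so
\eqref{eq:weak} and \eqref{eq:G} give
\[
\E'\tau(B^2)\le2mK^2\,d\,w\,\tau(P)\,\tau(G)\le4m^{-4}\,d\,w\,\eps_{i-1}\eps_{i-m}.
\]
This proves the first assertion.

\emph{The sum.} We have $\eps_i=\eps_{i-1}\sqrt{\eps_{i-m}}$, $\eps_{i-1}\le\eps_{i-m}$
and $\Delta_{i+1}^{-2}\le\min(4^{i+1},m^2)$. Hence
\[
\frac{D_i}{\eps_i\Delta_{i+1}^2}
\le2s\Big(4^{i+1}\sqrt{\eps_{i-1}}+4m^{-2}\sqrt{\eps_{i-m}}\Big).
\]
By \eqref{eq:geom}, the sum over $i\ge1$ is at most
$2s\sqrt\eps\,\big(32+4(m+1)/m^2\big)\le67s\sqrt\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:self}]
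We raise the reference level by $5$ each time the matrix stops being good, and we show
that this happens rarely. Put
\[
u_r=\beta+\ln(1/\eps)+5r,\qquad r\ge0 .
\]
By Lemma~\ref{lem:bulk},
\begin{equation}\label{eq:base}
\Nn(H_k-u_r,0)\le e^{\beta-u_r}\le\eps\qquad\text{at every regular time }k .
\end{equation}
Let $T_0=0$. For $r\ge1$, let $T_r$ be the first regular time $k>T_{r-1}$ at which
$H_k-u_r$ is not good, with $T_r=\infty$ if there is none. These are stopping times.

\emph{Step 1: if $T_{r-1}<\infty$, then $H_{T_{r-1}}-u_r+4$ is good.}
For $r=1$ this matrix is a negative multiple of $I$. Suppose the claim holds for $r$,
and let $k=T_r<\infty$. Then $H_{k-1}-u_r$ is good: by the claim if $k-1=T_{r-1}$, and
by the minimality of $T_r$ otherwise. Since
\[
H_k-u_{r+1}+4=H_k-u_r-1\preccurlyeq H_{k-1}-u_r,
\]
the claim holds for $r+1$. It follows that $H_k-u_r$ is good at all regular times
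$T_{r-1}\le k<T_r$.

\emph{Step 2: $\P(T_r<\infty\mid\F_{T_{r-1}})\le e^{-\sqrt x}$ on
$\{T_{r-1}<\infty\}$.}
Fix $i\ge1$. For $T_{r-1}\le k\le n$, write $k'=\min(k,T_r)$ and put
\[
V^{(i)}_k=\Mm(H_{k'}-u_r,a_i)\,\ind\{k'\text{ is regular}\}
+D_i\Big(1-\sum_{j\le k'}\frac{w_j}{\sg_*^2}\Big).
\]
By Step 1 and Lemma~\ref{lem:drift}, this is a nonnegative supermartingale from time
$T_{r-1}$ on. By Step 1 and Lemma~\ref{lem:good}(ii), its initial value is at most
$\eps_i^{3/2}\Delta_{i+1}^2+D_i$.

If $T_r<\infty$, then $T_r$ is regular and $H_{T_r}-u_r$ is not good. In view of
\eqref{eq:base}, this means that $V^{(i)}_{T_r}>\eps_i\Delta_{i+1}^2$ for some $i\ge1$.
Ville's inequality, \eqref{eq:geom} and \eqref{eq:sumD} bound the conditional
probability of this event by
\[
\sum_{i\ge1}\Big(\sqrt{\eps_i}+\frac{D_i}{\eps_i\Delta_{i+1}^2}\Big)
\le(1+67s)\sqrt\eps\le e^{-\sqrt x}.
\]

\emph{Step 3: conclusion.}
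Take $r=\lceil\sqrt x\rceil$. By Step 2, $\P(T_r<\infty)\le e^{-x}$. Together with
Lemma~\ref{lem:bulk}, this shows that on $E_0$, outside a set of probability at most
$2e^{-x}$, all times are regular and $T_r=\infty$. Then for each $k$ the matrix
$H_k-u_j$ is good for some $j\le r$, and so $H_k-u_r$ is good. By
Lemma~\ref{lem:good}(i),
\[
\lmax(S_k-2Q_k)\le1+u_r+\frac{8\ell}{\ln m}+\frac{13}2 .
\]
Finally, $u_r\le\beta+2\ln(1+s)+7\sqrt x+2\ln67+5$, and $2\ln67+25/2<21$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For an integer $m\ge4$, let $\Lambda_m=8\ell/\ln m+2\ln\kappa+7\sqrt x+21$. We have
$1+d\theta^2\sg_*^2\le\kappa(1+\theta^2\sg^2)$, so
$\ln(1+d\theta^2\sg_*^2)\le\ln\kappa+\theta^2\sg^2$. On $E$ we also have
$Q_k\preccurlyeq\sg^2$. Theorem~\ref{thm:self} therefore gives
\[
\max_{k\le n}\lmax(S_k)\le\beta+4\theta\sg^2+\Lambda_m/\theta
\]
on $E$, outside a set of probability at most $2e^{-x}$. The choice
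$\theta=\min\{\sqrt{\Lambda_m}/(2\sg),\,1/(m^3K)\}$ yields
\begin{equation}\label{eq:m}
\max_{k\le n}\lmax(S_k)\le\beta+4\sg\sqrt{\Lambda_m}+m^3K\Lambda_m .
\end{equation}
Since $\Lambda_4\le\Lambda$, the case $m=4$ proves \eqref{ber}.

To prove \eqref{ben}, let $y=\sg^2/(K^2\ell)$. If $y\le4^6$ or
$1+\ln\kappa+\sqrt x\ge\ell$, then $\Lambda\le CL$ and \eqref{ber} suffices. Otherwise
$L\le2\ell$, and we take $m=\lfloor y^{1/6}\rfloor\ge4$. Then $\ln m\ge(\ln y)/12$, so
$\Lambda_m\le CL$. Also $m^3K\le\sg/\sqrt\ell$, so
$m^3K\Lambda_m\le C\sg L/\sqrt\ell\le C\sg\sqrt{2L}$. Now \eqref{eq:m}
gives~\eqref{ben}.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}

\begin{lemma}\label{lem:folner}
Let $1\le j\le n$ be integers and suppose that $p\ge8\cdot4^{T}$, where
$T=n(2n/j)^j$. Then $\norm{\sum_{k\le n}\pi(g_k)}\ge\sqrt{jn}/12$ for all affine maps
$g_1,\dots,g_n$ of $\mathbb F_p$.
\end{lemma}

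\begin{proof}
Write $g_k(z)=a_kz+b_k$ and let $t=\lfloor n/j\rfloor$. Choose $j$ disjoint blocks of
$t$ indices each. Let $\mathcal J$ be the family of sets formed by taking at most one
index from each block. Then $n|\mathcal J|=n(t+1)^j\le T$. For $J\in\mathcal J$, put
$a_J=\prod_{k\in J}a_k$.

Draw $J\in\mathcal J$ with probability $2^{-j}t^{-|J|}$. Independently, draw $\gamma$
uniformly from $\{0,1\}^{\mathcal J\times\{1,\dots,n\}}$. Let $\mu$ be the law of
$(J,\gamma)$, and let $\nu$ be the law of the point
\[
z(J,\gamma)=a_J\sum_{J'\in\mathcal J}\sum_{k\le n}\gamma_{J',k}\,a_{J'}^{-1}b_k
\in\mathbb F_p .
\]

Fix an index $k$ in one of the blocks. Call $(J,\gamma)$ admissible if $J$ misses the
block of $k$ and $\gamma_{J\cup\{k\},k}=0$. The admissible pairs have $\mu$-measure
$1/4$. For such a pair, let $J^+=J\cup\{k\}$, and let $\gamma^+$ be $\gamma$ with that
coordinate changed to $1$. The map $(J,\gamma)\mapsto(J^+,\gamma^+)$ is injective, and
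\[
g_k\big(z(J,\gamma)\big)=z(J^+,\gamma^+),\qquad\mu(J^+,\gamma^+)=\mu(J,\gamma)/t .
\]
Applying the Cauchy--Schwarz inequality for each value of $z$, we get
\[
\sum_{z\in\mathbb F_p}\sqrt{\nu(z)\,\nu(g_kz)}
\ge\sum_{(J,\gamma)\text{ admissible}}\sqrt{\mu(J,\gamma)\,\mu(J^+,\gamma^+)}
=\frac1{4\sqrt t}.
\]

Let $\Pi$ be the permutation representation on $\mathbb F_p$, and consider the unit
vector $f=\sqrt\nu$. Indices outside the blocks contribute nonnegative terms, so
$\ip{f}{\sum_k\Pi(g_k)f}\ge j\sqrt t/4$. The component of $f$ along the constants
contributes at most $n|\supp\nu|/p\le T2^T/p\le1/8$ to this quadratic form. Hence
$\norm{\sum_k\pi(g_k)}\ge j\sqrt t/8$. Since $t\ge n/(2j)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $y=n/\ell$ and $j_0=\ell/(20\logg y)$. Suppose first that $p$ exceeds a suitable
universal constant, that $j_0\ge1$, and that $\ln n\le\ell/2$. Take
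$j=\min(n,\lfloor j_0\rfloor)$.

We claim that $j\ln(2n/j)\le0.3\,\ell$. If $j_0>n$, the left-hand side is
$n\ln2\le\ell/20$. If $j_0\le n$, we use that $t\mapsto t\ln(en/t)$ increases on $(0,n]$
to get
\[
j\ln(2n/j)\le\frac{\ell}{20\logg y}\ln\big(20e\,y\logg y\big)\le0.3\,\ell .
\]
Therefore $T\le e^{0.8\ell}=(\ln d)^{0.8}$, and $8\cdot4^T\le p$. By
Lemma~\ref{lem:folner}, the norm is at least $\sqrt{jn}/12$ for every choice of the
maps. Since $j\ge\min(n,j_0/2)$ and $1+\ell/\logg y\le21j_0$, this gives the first
claim in the present case. If $p$ is large and $n\le\ell/20$, the present case applies
with $j=n$, which gives the second claim.

In all remaining cases $\ell/\logg y$ is bounded by a universal constant. It then
suffices to note that $S=\sum_k\pi(g_k)$ satisfies $\E\norm S^2\ge\E\tau(S^*S)=n$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
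Let $X_k=\left(\begin{smallmatrix}0&U_k\\U_k^*&0\end{smallmatrix}\right)\in\Herm(2d)$.
Then $\lmax(S_n)=\norm{\sum_kU_k}$ and $Q_n\preccurlyeq n$. For unit vectors
$u=(u_1,u_2)$ and $v=(v_1,v_2)$, the conditional $L^2$ norm of $\ip{u}{X_kv}$ is at most
$(|u_1||v_2|+|u_2||v_1|)/\sqrt d\le1/\sqrt d$. So Theorem~\ref{thm:main} applies with
$\sg^2=n$, $K=1$, $\sg_*^2=n/d$, $\kappa=3$ and $\P(E)=1$. Doubling the dimension
changes $\ell$ by at most a factor of $2$.

Put $L_1=1+\ell/\logg(n/\ell)$. Integrating the tail in \eqref{ben} and using
\eqref{eq:beta}, we bound the left-hand side of \eqref{eq:iso1} by
$C(\sqrt{nL_1}+L_1)$. This proves \eqref{eq:iso1} if $L_1\le n$. Otherwise the trivial
bound $n$ is enough.

For \eqref{eq:iso2}, take $x=c\,\eta^4n\min(n,\logg d)$ with $c$ small. Then
$\sqrt x\le\sqrt c\,\eta^2n$. Since $n\ge C\eta^{-2}\ell$, we get
$4\sqrt{n\Lambda}+64\Lambda\le\eta n/2$. Next, $h(t)/t^2$ is decreasing and
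$h(d)\ge c'd\logg d$ for a universal $c'>0$. Hence
\[
\frac nd\,h\Big(\frac{\eta d}2\Big)\ge\frac{c'}4\,\eta^2n\logg d\ge x,
\]
which means that $\beta\le\eta n/2$. Now apply \eqref{ber}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
The nontrivial eigenvalues are bounded in absolute value by
$\max_{\pi\ne1}\norm{n^{-1}\sum_k\pi(g_k)}$. There are fewer than $k(G)$ such
representations, and each has $d_\pi\le|G|$. By \eqref{eq:iso2}, the failure
probability is at most
\[
2k(G)\,e^{-c\eta^4n^2}+2\sum_{\pi\ne1}\max(d_\pi,e)^{-c\eta^4n}
\le2k(G)\,e^{-c\eta^4n^2}+2e^{z(G)-c\eta^4n}\le\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cov}]
Let $T$ be the first time $k$ at which $\norm{\sum_{i\le k}(y_iy_i^\top-I)}>n$, with
$T=n$ if there is none. Put $X_k=(y_ky_k^\top-I)\,\ind\{k\le T\}$. By the
Cauchy--Schwarz and Minkowski inequalities, $w_k\le B$.

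Suppose that $\max_k|y_k|^2\le K$, and recall that $n\ge K\ge1$. Then
$\norm{X_k}\le K$, and $\sum_{k\le T}y_ky_k^\top\preccurlyeq2n+K\le3n$. Since
$(yy^\top-I)^2\preccurlyeq|y|^2yy^\top+I$, it follows that $Q_n\preccurlyeq4Kn$.

Apply \eqref{ben} to $X_k$ and to $-X_k$, with $\sg^2=4Kn$, $\sg_*^2=Bn$ and $x=6$. Here
$\kappa\le1+B/4$, and the total exceptional probability is $4e^{-6}<0.01$. With
$L_1=1+\ell/\logg(n/(K\ell))$, we obtain
\[
\max_{k\le n}\norm{S_k}\le C_B'\big(\sqrt{KnL_1}+KL_1\big)
\]
for some $C_B'$ depending only on $B$. If $n\ge C_BK\ell$ with $C_B$ large enough, the
right-hand side is at most $2C_B'\sqrt{KnL_1}\le n$. In that case the level $n$ is never
exceeded, so $T=n$ and $S_n=\sum_{k\le n}(y_ky_k^\top-I)$.
\end{proof}

\end{document}
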